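\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{f}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Sur}{\operatorname{Sur}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The pseudo-arc and universal minimal systems]{The pseudo-arc and other homogeneous plane continua as universal minimal systems}
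\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pestov proved that the circle is the universal minimal system of its group of circular order preserving homeomorphisms. We show that the other homogeneous plane continua behave in the same way, although they are not circularly ordered:
\begin{itemize}
\item The pseudo-arc is the universal minimal system of its homeomorphism group, and the stabilizer of a point is extremely amenable. This answers a question of Uspenskij from 2000.
\item The Bing--Jones circle of pseudo-arcs is the universal minimal system of the group of homeomorphisms which preserve the circular order of its maximal pseudo-arcs.
\item We list all minimal systems of these two groups. The circle is the only nontrivial tame system among them.
\end{itemize}
The main tool is an absorption theorem for minimal idempotent ultrafilters. It yields approximate Ramsey theorems for maps of the interval and of the annulus.
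\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every topological group $G$ has a \emph{universal minimal system} $M(G)$, a minimal compact $G$-space which admits a $G$-map onto every other one. It is unique up to isomorphism \cite{Ellis}. For noncompact locally compact groups it is never metrizable \cite{KPT}. For large groups, however, it can be a familiar object. V.~Pestov \cite{Pe98} discovered that
$$M(H_+(\T))=\T,$$
where $H_+(\T)$ is the group of circular order preserving homeomorphisms of the circle.

One line of later work concentrates on the circular order. Glasner and Megrelishvili showed that circularly ordered systems are tame \cite{GM-c}, and that $M(G)$ is a split circle for the automorphism group of the circularly ordered set $\mathbb Q/\Z$ \cite{GM-u}. Duchesne \cite{Du} computed $M(G)$ for the group of circle homeomorphisms preserving a certain lamination. Megrelishvili's recent study of circular orders \cite{Me} asks when $M(G)$ is circularly ordered. Our starting point is the complementary question: is the order really responsible for Pestov's theorem? That is, can a continuum $X$ with no order be the universal minimal system of its homeomorphism group $H(X)$?

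Most candidates fail. V.~Uspenskij \cite{Us} proved that the action on an infinite $M(G)$ is never $3$-transitive, which excludes the Hilbert cube and closed connected manifolds of dimension at least two. In fact $M(H(X))$ is not even metrizable for the Hilbert cube and closed manifolds of dimension at least three \cite{GTZ}, nor for most closed surfaces and the Menger curve \cite{BCV}. For the Cantor set \cite{GW} and the Lelek fan \cite{BaKw} it is metrizable, but it is a space of maximal chains in $X$. Uspenskij singled out the \emph{pseudo-arc} $P$, whose homeomorphism group is transitive but not $2$-transitive, and asked whether $M(H(P))=P$; see \cite{Us} and also \cite{Pe06}. To our knowledge, even the metrizability of $M(H(P))$ has been unknown. For recent work on homeomorphism groups of continua we refer to \cite{Iyer}.

We answer Uspenskij's question affirmatively, and we treat all homogeneous plane continua.

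\begin{itemize}
\item Theorem \ref{t:P} shows that point stabilizers in $H(P)$ are extremely amenable and that
$$M(H(P))=P.$$
\item The \emph{circle of pseudo-arcs} $\Psi$ is a union of disjoint pseudo-arcs indexed by $\T$. Let $H_+(\Psi)$ be the group of homeomorphisms which preserve their circular order. Theorem \ref{t:Psi} shows that
$$M(H_+(\Psi))=\Psi.$$
\item By the classification of Hoehn and Oversteegen \cite{HO}, it follows that \emph{every homogeneous plane continuum $X$ is the universal minimal system of a subgroup of index at most two in $H(X)$} (Corollary \ref{c:plane}).
\item The combinatorial core is an approximate Ramsey theorem for arbitrary continuous surjections of $[0,1]$ fixing $0$ (Theorem \ref{t:R1}), together with a version for the annulus (Theorem \ref{t:R2}).
\item Both rest on Section \ref{s:abs}. There we equip a semigroup of ultrafilters with a pseudometric in which errors do not accumulate under multiplication. Connectedness then forces the maximal groups of the minimal ideal to have diameter zero (Theorem \ref{t:abs}).
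\item Section \ref{s:tame} lists the minimal systems of $H(P)$ and $H_+(\Psi)$ and decides which are tame.
\end{itemize}

Results taken from the literature are mostly stated as Facts. Section \ref{s:lim} is a version of the projective Fra\"{\i}ss\'e theory of Irwin and Solecki \cite{IS}, in the approximate form of Barto\v{s} and Kubi\'s \cite{BaKu}. Lemma \ref{l:KPT} follows the method of Kechris, Pestov and Todor\v{c}evi\'c \cite{KPT}; see also \cite{MT}. We include proofs in the forms we need. The new contributions are Theorems \ref{t:abs}, \ref{t:R1}, \ref{t:R2}, \ref{t:P}, \ref{t:Psi} and their consequences. A reader interested only in the pseudo-arc may skip Lemma \ref{l:families}, Section \ref{s:Psi} and the second half of Section \ref{s:Ramsey}.

\section{Maps of the interval: basic properties}

Put $I=[0,1]$ and $\T=\R/\Z$. We also regard $\T$ as $I$ with its endpoints identified. Maps between topological spaces are continuous, and composition is written by juxtaposition. Finite products carry the maximum metric, $d(f,g)$ is the uniform distance, and $\|f\|$ is the supremum norm. For a compact metric space $X$, the group $H(X)$ is Polish in the topology of uniform convergence.

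A map $f$ on $X$ is a \emph{$\delta$-map} if all its fibers have diameter less than $\delta$. By compactness, there is then $\eta>0$ such that $d(fz,fz')\le\eta$ implies $d(z,z')<\delta$.

Let $\Sur$ be the monoid of all maps of $I$ onto $I$, and let
$$\Sur_0=\{h\in\Sur: h(0)=0\}.$$
Piecewise linear (PL) maps are dense in both monoids.

\begin{f}[Mountain climbing theorem; see \cite{Wh,GPY}] \label{f:mountain}
If $h,h'\colon I\to I$ are PL maps fixing $0$ and $1$, then $hk=h'k'$ for some PL maps $k,k'\colon I\to I$ fixing $0$ and $1$.
\end{f}

\begin{lem} \label{l:amalg}
Let $h,h'$ be PL maps of $I$ onto the same interval $[0,r]$. Then $hk=h'k'$ for some PL maps $k,k'\in\Sur$. If $h(0)=h'(0)=0$, we can take $k,k'\in\Sur_0$.
\end{lem}
\begin{proof}
The case $r=0$ is trivial, so after rescaling let $r=1$. Precompose $h$ with a PL surjection of $I$ which starts at a zero of $h$ and ends at a point where $h=1$. If $h(0)=0$, let it start at $0$. Do the same for $h'$ and apply Fact \ref{f:mountain}.
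\end{proof}

\begin{f}[Crooked maps; \cite{Bing51}, see also \cite{BaKu}] \label{f:crooked}
For every $\delta>0$ there is a $\delta$-crooked map $h\in\Sur_0$. This means that for all $a<b$ in $I$ there are $a\le b'\le a'\le b$ with $|h(a)-h(a')|<\delta$ and $|h(b)-h(b')|<\delta$.
\end{f}

\begin{remark} \label{r:crooked}
If $h$ is $\delta$-crooked and $J,J'\subseteq I$ are intersecting intervals, then one of $h(J),h(J')$ lies in the $\delta$-neighborhood of the other. Otherwise choose $a\in J$ and $b\in J'$ with $d(h(a),h(J'))\ge\delta$ and $d(h(b),h(J))\ge\delta$, say $a<b$. Then $b'\notin J$, so $b'\in J'$. Hence $a'\in J'$, which contradicts the choice of $a$.
\end{remark}

\subsection*{Mountain climbing with a parameter}

A \emph{family} over a space $J$ is a map $t\mapsto h_t$ from $J$ to $\Sur$.

\begin{lem} \label{l:families}
Let $h,h'$ be families over $[t_0,t_1]$, where $t_0<t_1$, and let $\eps>0$. Put
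$$\Lambda_t=\{(k,k')\in\Sur\times\Sur:\ \|h_tk-h'_tk'\|<\eps\}.$$
Then every $\Lambda_t$ is nonempty. Any choice of elements of $\Lambda_{t_0}$ and $\Lambda_{t_1}$ extends to a continuous selection $t\mapsto(k_t,k'_t)\in\Lambda_t$.
\end{lem}
\begin{proof}
Lemma \ref{l:amalg}, applied to PL approximations, gives $\Lambda_t\ne\emptyset$.

Next, $\Lambda_t$ is path connected. Regard $\alpha,\beta\in\Lambda_t$ as paths in the square $I^2$. Since $\alpha$ meets both vertical sides and $\beta$ meets both horizontal sides, their images intersect. So the union of the images carries a path $\omega$, defined on $[0,3]$, which runs through $\alpha$ on $[0,1]$ and through $\beta$ on $[2,3]$. Restrict $\omega$ to $[0,r]$ for $1\le r\le3$, then to $[r,3]$ for $0\le r\le2$, and reparametrize affinely. Each restriction contains $\alpha$ or $\beta$, so both its coordinates are onto. This is a path from $\alpha$ to $\beta$ in $\Lambda_t$.

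A compact subset of $\Lambda_t$ lies in $\Lambda_{t'}$ for all $t'$ near $t$. Hence there are $t_0=r_0<\dots<r_m=t_1$ and pairs $\alpha_1,\dots,\alpha_m$ such that $\alpha_i\in\Lambda_t$ for $t\in[r_{i-1},r_i]$, and $\alpha_1,\alpha_m$ are the prescribed pairs. For $0<i<m$, join $\alpha_i$ to $\alpha_{i+1}$ by a path in $\Lambda_{r_i}$, and run through it while $t$ crosses a sufficiently short interval around $r_i$.
\end{proof}

\section{Generic inverse limits and the pseudo-arc} \label{s:lim}

\begin{lem} \label{l:generic}
Let $A$ be a compact metric space and $\Mcal$ a monoid of maps of $A$ onto $A$. Assume that for all $h,h'\in\Mcal$ and $\eps>0$ there are $k,k'\in\Mcal$ with $d(hk,h'k')<\eps$. Then there is an inverse sequence of copies of $A$, with bonding maps in $\Mcal$, whose limit $X$ and projections $\pi_n\colon X\to A$ have the following property. For all $h,h'\in\Mcal$, $n\in\N$ and $\eps>0$ there are $k\in\Mcal$ and $m\in\N$ with $d(hk\pi_m,h'\pi_n)<\eps$.
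\end{lem}
\begin{proof}
It suffices to consider $h,h'$ from a countable dense subset of $\Mcal$ and rational $\eps$. Enumerate the quadruples $(h,h',n,\eps)$ so that the $m$-th one has $n\le m$. Given the bonding maps $b_0,\dots,b_{m-1}$, choose $k,b_m\in\Mcal$ with $d(hk,h'b_n\cdots b_{m-1}b_m)<\eps$. In the limit, where $\pi_i=b_i\pi_{i+1}$, we get $d(hk\pi_{m+1},h'\pi_n)<\eps$.
\end{proof}

The maps $\pi_n$ are onto. Given $\delta>0$, they are $\delta$-maps for all large $n$. By the Stone--Weierstrass theorem, every $f\in C(X)$ is, for all large $n$, within $\delta$ of a function $\bar f\pi_n$ with $\bar f\in C(A)$.

\begin{lem}[Back and forth] \label{l:bf}
Let $X,A$ be compact metric spaces and $\Rcal$ a set of pairs of maps of $X$ onto $A$. Assume that for every $(f,f')\in\Rcal$ and $\delta>0$ there are $(g,g')\in\Rcal$ and a map $h\colon A\to A$ with
$$d(hg,f)<\delta,\qquad d(hg',f')<\delta,$$
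where either one of $g,g'$, at our choice, may be required to be a $\delta$-map.

Then for every $(f,f')\in\Rcal$ and $\eps>0$ there is $\gamma\in H(X)$ with $d(f\gamma,f')\le\eps$. Moreover, $\gamma(z')=z$ whenever $g(z)=g'(z')$ for all $(g,g')\in\Rcal$.
\end{lem}
\begin{proof}
We construct $(f_n,f'_n)\in\Rcal$ and $\eta_n>0$, starting with $(f,f')$ and $\eta_0=\eps$. Apply the assumption to $(f_n,f'_n)$ with $\delta=\min\{\eta_n/3,1/(n+1)\}$. This gives $(f_{n+1},f'_{n+1})$ and $h$, where the $\delta$-map is $f_{n+1}$ for even $n$ and $f'_{n+1}$ for odd $n$. Choose $\eta_{n+1}$ so small that
\begin{itemize}
\item $h$ sends $\eta_{n+1}$-close points to $\eta_n/3$-close points;
\item points with $2\eta_{n+1}$-close images under the chosen $\delta$-map are $\delta$-close.
\end{itemize}
By the first condition the closed sets $R_n=\{(z,z'): d(f_nz,f'_nz')\le\eta_n\}$ decrease. Each projects onto both factors of $X\times X$, and hence so does $R=\bigcap_nR_n$. By the second condition, each coordinate of a point of $R$ determines the other. Thus $R=\{(\gamma z',z'):z'\in X\}$ for a homeomorphism $\gamma$, which has the required properties.
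\end{proof}

\subsection*{The pseudo-arc}

A continuum is a nonempty compact connected metric space. A nondegenerate continuum is \emph{chainable} (resp.\ \emph{circle-like}) if it admits a $\delta$-map onto $I$ (resp.\ $\T$) for every $\delta>0$. It is \emph{hereditarily indecomposable} if, of any two intersecting subcontinua, one contains the other.

\begin{f}[Bing \cite{Bing48,Bing51}] \label{f:Bing}
Up to homeomorphism there is exactly one nondegenerate chainable hereditarily indecomposable continuum, the pseudo-arc $P$. It is homogeneous, that is, $H(P)$ acts transitively.
\end{f}

Fix $x\in P$. Let $H(P)_x$ be its stabilizer, and let $\Ecal_P$ be the set of maps $f$ of $P$ onto $I$ with $f(x)=0$.

\begin{prop} \label{p:P}
There are $\pi_n\in\Ecal_P$ such that the following hold.
\begin{enumerate}
\item Let $f\in\Ecal_P$ and $\delta>0$. For all large $n$, $\pi_n$ is a $\delta$-map and $\|h\pi_n-f\|<\delta$ for some $h\in\Sur_0$.
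\item For all $f,f'\in\Ecal_P$ and $\eps>0$ there is $\gamma\in H(P)_x$ with $\|f\gamma-f'\|\le\eps$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{l:amalg}, we can apply Lemma \ref{l:generic} to $\Mcal=\Sur_0$. Let $X$ be the limit, and let $\Ecal$ be the set of maps of $X$ onto $I$ which vanish at $(0,0,\dots)$. We verify (1) and (2) for this pointed continuum, and then show that $X$ is a pseudo-arc. By homogeneity this is enough.

(1) Choose $\bar f\in C(I)$ with $\|\bar f\pi_n-f\|\le\eta<1/2$. Let $c\colon\R\to I$ equal $0$ up to $\eta$, equal $1$ from $1-\eta$ on, and be affine in between. Then $h=c\bar f\in\Sur_0$ and $\|h\pi_n-f\|\le2\eta$.

Together with Lemma \ref{l:generic}, this gives a lifting property:
\begin{equation} \label{e:lift}
\forall f\in\Ecal\ \ \forall h\in\Sur_0\ \ \forall\delta>0\ \ \exists g\in\Ecal\quad \|hg-f\|<\delta.
\end{equation}

(2) Apply Lemma \ref{l:bf} to $\Rcal=\Ecal\times\Ecal$. To check its assumption, approximate one of $f,f'$ by $h\pi_n$ and lift the other through $h$ by \eqref{e:lift}.

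Clearly $X$ is a nondegenerate chainable continuum. Let $C,C'$ be intersecting subcontinua. Apply \eqref{e:lift} to $f=\pi_n$ and a $\delta$-crooked $h$. By Remark \ref{r:crooked}, one of $\pi_n(C),\pi_n(C')$ lies in the $3\delta$-neighborhood of the other. Since $\delta$ is arbitrary, one of them contains the other. The same inclusion holds for infinitely many $n$, and therefore holds for $C$ and $C'$. Now use Fact \ref{f:Bing}.
\end{proof}

\section{The circle of pseudo-arcs} \label{s:Psi}

\begin{f}[Bing--Jones \cite{BJ}; see also \cite{Lewis}] \label{f:BJ}
Up to homeomorphism there is exactly one circle-like continuum $\Psi$ which admits an open map $q\colon\Psi\to\T$ whose fibers are all pseudo-arcs. It is homogeneous and embeds in the plane. Every homeomorphism of $\Psi$ permutes the fibers of $q$, which are its maximal indecomposable subcontinua.
\end{f}

Thus every $\gamma\in H(\Psi)$ induces a homeomorphism of $\T$. Let $H_+(\Psi)$ consist of those $\gamma$ for which the induced map preserves the circular order, that is, has degree one. Uniformly close circle maps have the same degree, so $H_+(\Psi)$ is an open subgroup. Its index is at most two. We put $P_0=q^{-1}(0)$.

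\subsection*{Full functions}

Consider a compact metric space with an open map onto $\T$, or onto an arc, whose fibers are connected. A continuous real function on it is \emph{full} if it maps every fiber onto $I$. For instance, the full functions on the annulus $\A=\T\times I$ are exactly the families over $\T$.

For any continuous $f$, the minimum $m$ and the maximum $M$ of $f$ on a fiber depend continuously on the fiber. If the oscillation $M-m$ is positive on every fiber, then the \emph{normalization}
$$f^\natural=\frac{f-m}{M-m}$$
is full. On each fiber $f^\natural-f$ is an affine function of $f$, so
\begin{equation} \label{e:norm1}
|f^\natural-f|\le\max\{|m|,|1-M|\}.
\end{equation}
Changing $f$ by at most $r$ changes the numerator and the denominator by at most $2r$. Hence
\begin{equation} \label{e:norm2}
\|f^\natural-g^\natural\|\le12\|f-g\|\quad\text{if $f,g$ have oscillation $\ge1/3$ on every fiber.}
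\end{equation}

Let $\Sigma$ be the set of full functions on $\Psi$. For a family $h$ and a full function $f$ we write $h[f](z)=h_{q(z)}(f(z))$. This function is again full.

\begin{prop} \label{p:Psi}
There are $\xi_n\in\Sigma$ such that the following hold for $\pi_n=(q,\xi_n)\colon\Psi\to\A$.
\begin{enumerate}
\item Let $f\in\Sigma$ and $\delta>0$. For all large $n$, $\pi_n$ is a $\delta$-map and $\|h[\xi_n]-f\|<\delta$ for some family $h$ over $\T$.
\item Let $J\subsetneq\T$ be a closed arc, a point, or empty. Let $b$ be a full function on $q^{-1}(J)$, $h$ a family over $\T$, $f\in\Sigma$ and $\eps>0$. If $|h[b]-f|<\eps$ on $q^{-1}(J)$, then $b$ extends to $g\in\Sigma$ with $\|h[g]-f\|<\eps$.
\item Every map of a fiber onto $I$ extends to an element of $\Sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the monoid of maps $(t,u)\mapsto(t,h_t(u))$ of $\A$, where $h$ is a family over $\T$. It satisfies the assumption of Lemma \ref{l:generic}, by Lemma \ref{l:families} with the same pair prescribed at $t=0$ and $t=1$. Let $X$ be the limit. Its projections have the form $\pi_n=(q,\xi_n)$. The map $q$ is open, because $q(\pi_n^{-1}U)$ is the projection of $U\subseteq\A$ to $\T$. Its fibers are inverse limits of intervals, and each $\xi_n$ is full. We prove (1)--(3) for $X$ and then identify $X$ with $\Psi$.

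(1) Approximate $f$ by $\bar f\pi_n$ and take $h=\bar f^{\,\natural}$, using \eqref{e:norm1}. By Tietze's theorem, the same argument works for a full function defined only over an arc or a point.

(2) For $J=\emptyset$ this follows from (1) and Lemma \ref{l:generic}. Let $J\ne\emptyset$. Extend $b$ by Tietze's theorem and normalize it near $q^{-1}(J)$. We may then assume that $b$ is defined and full over a closed arc $J'\subsetneq\T$ containing $J$ in its interior, and that $|h[b]-f|<\eps'$ over $J'$ for some $\eps'<\eps$.

Let $\eta>0$ be small. By (1) there are $n$ and families $\bar f$ over $\T$ and $\bar b$ over $J'$ such that $\bar f[\xi_n]$ and $\bar b[\xi_n]$ are within $\eta$ of $f$ and $b$. Since $\xi_n$ is full and $\eta$ is small, $\|\bar f_t-h_t\bar b_t\|<\eps'$ for $t\in J'$. Lemma \ref{l:families}, applied on the complementary arc, gives families $k,k'$ over $\T$ with
$$\|\bar f_tk_t-h_tk'_t\|<\eps'\quad(t\in\T),\qquad (k_t,k'_t)=(\id,\bar b_t)\quad(t\in J').$$
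By the case $J=\emptyset$ there is $g_1\in\Sigma$ with $k[g_1]$ as close to $\xi_n$ as we wish. For a sufficiently close choice, $g_2=k'[g_1]$ is within $2\eta$ of $b$ over $J'$ and satisfies $\|h[g_2]-f\|<\eps'+2\eta$. Take a map $\mu\colon\T\to I$ which equals $1$ on $J$ and is supported in the interior of $J'$. Put
$$g=\bigl(g_2+(\mu q)\cdot(b-g_2)\bigr)^\natural.$$
By \eqref{e:norm1}, $g=b$ over $J$ and $\|g-g_2\|\le4\eta$. Since $h$ is uniformly continuous on $\A$, we get $\|h[g]-f\|<\eps$ if $\eta$ is small enough.

(3) The given map $b$ is close, on its fiber, to $f=k\xi_n$ for some $k\in\Sur$ and some $n$. Apply (2) with $h_t=\id$.

It remains to check the conditions of Fact \ref{f:BJ}. The fibers of $q$ are nondegenerate and chainable. They are hereditarily indecomposable by the argument of Proposition \ref{p:P}, using (2) for constant crooked families. To see that the continuum $X$ is circle-like, let $c(y)=d(y,2\Z)$ and consider the family $h_t(u)=c(2Nt+2u)$, where $N$ is a positive integer. Choose $g\in\Sigma$ with $\|h[g]-\xi_n\|<1/N$, and put $\lambda=q+g/N\colon X\to\T$. This map is onto, $d(\lambda,q)\le1/N$, and $h[g]=c(2N\lambda)$. So $\pi_n$ varies by at most $2/N$ on each fiber of $\lambda$. Taking first $n$ and then $N$ large makes $\lambda$ a $\delta$-map.
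\end{proof}

\subsection*{Homeomorphisms}

Let $\Ecal_\Psi$ be the set of maps
$$(\tau q,f)\colon\Psi\to\A,$$
where $f\in\Sigma$ and $\tau$ is a nondecreasing map of $I$ onto $I$, regarded as a map of $\T$. All these maps are onto. Let $\Mcal_\A$ be the monoid of maps
$$\Phi(t,u)=(\varphi(t),h_t(u))$$
of $\A$, where $\varphi$ is an increasing homeomorphism of $I$ and $h$ is a family over $\T$. We write $\Phi=(\varphi,h)$. Clearly $\Mcal_\A\Ecal_\Psi\subseteq\Ecal_\Psi$. By Proposition \ref{p:Psi}(1), every element of $\Ecal_\Psi$ is, for all large $n$, close to a map $\Phi\pi_n$ with $\Phi\in\Mcal_\A$.

The second assertion below goes back to \cite{BJ}.

\begin{prop} \label{p:homPsi} \
\begin{enumerate}
\item For all $\zeta,\zeta'\in\Ecal_\Psi$ and $\eps>0$ there is $\gamma\in H_+(\Psi)$ with $d(\zeta\gamma,\zeta')\le\eps$.
\item Every $\alpha\in H(P_0)$ extends to an element of $H_+(\Psi)$.
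\end{enumerate}
\end{prop}
\begin{proof}
In both cases we use Lemma \ref{l:bf} with $\eps<1/2$. Comparing the degrees of the first coordinates shows that the resulting homeomorphism lies in $H_+(\Psi)$.

(1) Take $\Rcal=\Ecal_\Psi\times\Ecal_\Psi$. Approximate $\zeta$ by $\Phi\pi_n$, where $\Phi=(\varphi,h)$. Write $\zeta'=(\tau'q,f')$ and put $\sigma=\varphi^{-1}\tau'$. Proposition \ref{p:Psi}(2), for $J=\emptyset$ and the family $t\mapsto h_{\sigma(t)}$, gives $g'\in\Sigma$ such that $\Phi(\sigma q,g')$ is close to $\zeta'$. The roles of $\zeta,\zeta'$ can be interchanged.

(2) Let $\Rcal$ consist of the pairs $((q,f),(q,f'))$ with $f,f'\in\Sigma$ and $f\alpha=f'$ on $P_0$. It is nonempty by Proposition \ref{p:Psi}(3). Given such a pair, take $g=\xi_n$ and $h$ with $\|h[g]-f\|<\delta$. Then $|h_0g\alpha-f'|<\delta$ on $P_0$. By Proposition \ref{p:Psi}(2), $g\alpha$ extends to $g'\in\Sigma$ with $\|h[g']-f'\|<\delta$. The symmetric step uses $\alpha^{-1}$. By the last assertion of Lemma \ref{l:bf}, the resulting homeomorphism extends $\alpha$.
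\end{proof}

Finally, we need paths in $\Sigma$ whose length does not depend on their endpoints.

\begin{lem} \label{l:paths}
Let $f,f'\in\Sigma$, and let $\mu\colon\T\to I$ be a map such that $\mu q=1$ wherever $f\ne f'$. Then there is a path $(f_\lambda)_{\lambda\in I}$ in $\Sigma$ from $f$ to $f'$ such that $\|f_\lambda-f_{\lambda'}\|\le36|\lambda-\lambda'|$, and $f_\lambda=f$ wherever $\mu q=0$.
\end{lem}
\begin{proof}
Choose $n$ and $0<\eta<1$ such that $f$ and $f'$ vary by at most $1/3$ on each set $\{z: q(z)=t,\ \xi_n(z)\le\eta\}$. Put $w_0=\min\{1,\xi_n/\eta\}$ and $w=(\mu q)\cdot w_0$. Consider the polygonal path with vertices
$$f,\qquad f+w,\qquad f'+w,\qquad f'.$$
Its length is at most $3$.

For $r\in I$, the oscillation of $f+rw_0$ on any fiber is at least $\max\{1-r,r-1/3\}\ge1/3$. The same holds for $f'$. This covers the first and last segments. It also covers the middle segment on fibers where $\mu q<1$, since $f=f'$ there. On the remaining fibers, every function in the middle segment has oscillation at least $2/3$. Now normalize the path and use \eqref{e:norm1} and \eqref{e:norm2}.
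\end{proof}

\section{Ultrafilters and absorbing idempotents} \label{s:abs}

Let $\Omega$ be a topological space with a map $q\colon\Omega\to(0,1)$. Let $V$ be the additive group of bounded maps from $\Omega$ to $\R$, or to $\R^2$. For $0<s<1$ and $\eps\ge0$ put
\begin{align*}
V_s&=\{v\in V:\ \text{for some $s'<1$, $v$ vanishes where $q\le s$ and where $q\ge s'$}\},\\
B(\eps,s)&=\{v\in V_s:\ \|v\|\le\eps\}.
\end{align*}

Let $\beta V$ be the compact space of ultrafilters on the \emph{discrete} group $V$. A property holds for \emph{$p$-almost every} $v$ if it holds on a member of $p$. A function $\theta$ with values in $V$, defined $p$-almost everywhere, has an image ultrafilter $\theta p$. Addition extends to an associative, noncommutative operation on $\beta V$, which we write multiplicatively:
$$D\in pp'\iff\{v: D-v\in p'\}\in p.$$
Its neutral element $\one$ is the principal ultrafilter at $0$. Idempotents are ordered by $e\le e'$ iff $ee'=e'e=e$.

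\begin{f}[{\cite[Chapters 1, 2 and 4]{HS}}] \label{f:idem}
Let $S$ be a closed submonoid of $\beta V$. Below every idempotent of $S$ there is a minimal idempotent $e$ of $S$. For such $e$, the set $eSe$ is a group with neutral element $e$, and $e$ belongs to every nonempty two-sided ideal of $S$.
\end{f}

\begin{defin}
For $p,p'\in\beta V$, let $\partial(p,p')\in[0,\infty]$ be the infimum of all $\eps$ such that
$$D+B(\eps,s)\in p'\quad\text{for all } D\in p\text{ and all } 0<s<1.$$
\end{defin}

\begin{lem} \label{l:metric} \
\begin{enumerate}
\item $\partial$ is a pseudometric, possibly with infinite values.
\item $\partial(p_1\cdots p_n,\,p'_1\cdots p'_n)\le\max_i\partial(p_i,p'_i)$.
\item Suppose that for every $s$ we have $\theta v-\theta'v\in B(\eps,s)$ for $p$-almost every $v$. Then $\partial(\theta p,\theta'p)\le\eps$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Clearly $\partial(p,p)=0$. The triangle inequality follows from $B(\eps,s)+B(\eps',s)\subseteq B(\eps+\eps',s)$. For symmetry, let $\eps>\partial(p,p')$, $B=B(\eps,s)$ and $D'\in p'$. If the complement $D$ of $D'+B$ were in $p$, then $D+B\in p'$ would meet $D'$. This is impossible because $B=-B$.

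(2) It suffices to take $n=2$. Let $\eps$ exceed both distances, let $D\in p_1p_2$, and fix $s$. The set $D_1=\{v: D-v\in p_2\}$ is in $p_1$, so $D_1+B(\eps,s)\in p'_1$. Let $v\in D_1$ and $u\in B(\eps,s)$. Choose $s'\in(s,1)$ such that $u$ vanishes where $q\ge s'$. By disjointness of supports, $u+B(\eps,s')\subseteq B(\eps,s)$. Therefore
$$\bigl(D+B(\eps,s)\bigr)-(v+u)\ \supseteq\ (D-v)+B(\eps,s')\ \in\ p'_2.$$
This shows that $D+B(\eps,s)\in p'_1p'_2$.

(3) If $D\in\theta p$, then $\theta'v\in D+B(\eps,s)$ for $p$-almost every $v$.
\end{proof}

\begin{defin}
Let $S$ be a submonoid of $\beta V$.
\begin{enumerate}
\item $S$ is \emph{chain connected} if for every $w\in S$ and $\eps>0$ there are $\one=w_0,w_1,\dots,w_n=w$ in $S$ with $\partial(w_{i-1},w_i)\le\eps$ for all $i$.
\item An idempotent $e\in S$ is \emph{absorbing in $S$} if $\partial(ewe,e)=0$ for every $w\in S$.
\end{enumerate}
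\end{defin}

By Lemma \ref{l:metric}, an idempotent $e$ which is absorbing in $S$ satisfies
\begin{equation} \label{e:abs}
\partial(ewe,e)\le\partial(w,S)\qquad\text{for every } w\in\beta V.
\end{equation}

\begin{thm}[Absorption] \label{t:abs}
Let $S$ be a chain connected submonoid of $\beta V$, and let $e\in S$ be an idempotent such that $eSe$ is a group. Then $e$ is absorbing in $S$.
\end{thm}
\begin{proof}
Given $w\in S$ and $\eps>0$, take a chain $w_0,\dots,w_n$ as in the definition. In the group $eSe$ put
$$x_i=ew_ie,\qquad y_i=x_ix_{i-1}^{-1}.$$
Lemma \ref{l:metric}(2) gives $\partial(x_i,x_{i-1})\le\eps$, and then
$$\partial(y_i,e)=\partial(x_ix_{i-1}^{-1},\,x_{i-1}x_{i-1}^{-1})\le\eps.$$
Since $x_0=e$, we have $ewe=y_n\cdots y_1$. One more application of the same lemma yields
$$\partial(ewe,e)=\partial(y_n\cdots y_1,\,e\cdots e)\le\eps. \qedhere$$
\end{proof}

\section{Approximate Ramsey theorems} \label{s:Ramsey}

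\begin{defin}
Let $\Ecal$ be a set of maps $X\to A$, and let $F$ be a finite set of maps $A\to A$ with $F\Ecal\subseteq\Ecal$. We say that $F$ is \emph{Ramsey for $\Ecal$} if for every $\eps>0$ and every finite cover of $\Ecal$ there are a member $C$ of the cover and $g\in\Ecal$ such that
$$d(hg,C)<\eps\qquad\text{for all } h\in F.$$
\end{defin}

\subsection*{The interval}

Here $\Omega=(0,1)$, $q=\id$, and $V$ consists of real functions. We extend the elements of $V_s$ by zero to $I$. Let $S$ be the set of all $p\in\beta V$ such that, for every $s$, $p$-almost every $v$ lies in $V_s$ and takes values in $I$.

If $v\in V_s$ and $p'\in S$, then $p'$-almost every $v'$ has support disjoint from that of $v$. This has two consequences. First, $S$ is a closed submonoid. Second, if $h\colon I\to I$ fixes $0$, then $h\circ(v+v')=hv+hv'$ for such $v,v'$. So $v\mapsto hv$ induces a continuous monoid homomorphism
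$$h_*\colon S\to S,\qquad\text{and}\qquad (hk)_*=h_*k_*.$$

These homomorphisms are not onto, because a path need not lift through a fold of $h$. We therefore pass to the ultrafilters which lift through every PL map. For $r\in I$, let $\Lcal_r$ be the set of PL maps of $I$ onto $[0,r]$ which fix $0$, and define the closed submonoid
$$S_r=\bigcap_{h\in\Lcal_r}h_*S.$$
Note that $S_0=\{\one\}$. Let $m_r\in\Lcal_r$ be the map $u\mapsto ru$.

\begin{lem} \label{l:levels} \
\begin{enumerate}
\item If $h\colon I\to I$ is PL and fixes $0$, then $h_*S_r=S_{r'}$, where $r'=\max h([0,r])$.
\item If $r\le r'$, then $S_r\subseteq S_{r'}$, and $\partial(w,S_r)\le r'-r$ for every $w\in S_{r'}$.
\item Every $S_r$ is chain connected.
\item If $e$ is a minimal idempotent of $S_1$, then $e$-almost every $v$ belongs to $\Sur_0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma \ref{l:amalg}, the compact sets $k_*S$ with $k\in\Lcal_1$ form a downward directed family. Hence, for $h\in\Lcal_{r'}$,
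$$h_*S_1=\bigcap_{k\in\Lcal_1}(hk)_*S.$$
Each $hk$ lies in $\Lcal_{r'}$. Conversely, for every $h'\in\Lcal_{r'}$, Lemma \ref{l:amalg} gives $k,k'\in\Lcal_1$ with $(hk)_*S=(h'k')_*S\subseteq h'_*S$. So the intersection equals $S_{r'}$. This is the case $r=1$. In general, $h_*S_r=h_*(m_r)_*S_1=(hm_r)_*S_1=S_{r'}$.

(2) Given $h\in\Lcal_{r'}$, choose $t$ with $\max h([0,t])=r$. Then $hm_t\in\Lcal_r$, so $S_r\subseteq(hm_t)_*S\subseteq h_*S$. Thus $S_r\subseteq S_{r'}$.

Now let $w\in S_{r'}$, where $r'>0$. Then $w$-almost every $v$ takes values in $[0,r']$. By (1) and Lemma \ref{l:metric}(3), the ultrafilter $(m_{r/r'})_*w$ lies in $S_r$ and is within $r'-r$ of $w$.

(3) For $w\in S_r$, the ultrafilters $(m_\lambda)_*w\in S_{\lambda r}\subseteq S_r$, $\lambda\in I$, join $\one$ to $w$. By Lemma \ref{l:metric}(3), this path is $1$-Lipschitz for $\partial$.

(4) Let $U$ be the set of $p\in S$ such that $\max v=1$ for $p$-almost every $v$. It is a nonempty closed two-sided ideal of $S$. The compact sets $k_*U\subseteq U$ with $k\in\Lcal_1$ are downward directed, so $U\cap S_1\ne\emptyset$. By Fact \ref{f:idem}, $e\in U$.
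\end{proof}

\begin{thm} \label{t:R1}
Every finite set $F\subseteq\Sur_0$ is Ramsey for $\Sur_0$, and hence for $\Ecal_P$.
\end{thm}
\begin{proof}
The second assertion follows from the first by pulling a cover of $\Ecal_P$ back along the isometric map $g\mapsto g\pi_0$. For the first, we may assume by approximation that $F\subseteq\Lcal_1$. Fix an integer $N$ with $1/N<\eps$.

\smallskip
\emph{Step 1: A chain of idempotents.}
For $h\in F$ and $0\le i<N$, let $r(h,i)$ be the first point at which $h$ takes the value $i/N$. Put $r(h,N)=1$. List all these numbers as $0=r_0<r_1<\dots<r_n=1$. By Fact \ref{f:idem} and Lemma \ref{l:levels}(2), there are idempotents
$$\one=e_0\ge e_1\ge\dots\ge e_n$$
such that $e_j$ is minimal in $S_{r_j}$.

For $h\in F$ and $0\le i\le N$, put $E_i=h_*e_j$, where $r_j=r(h,i)$. Then
$$\one=E_0\ge E_1\ge\dots\ge E_N=h_*e_n.$$
By Lemma \ref{l:levels}(1), $h_*$ maps $S_{r_j}$ onto $S_{i/N}$. So $E_iS_{i/N}E_i$ is a group, being the image of the group $e_jS_{r_j}e_j$. By Lemma \ref{l:levels}(3) and Theorem \ref{t:abs}, $E_i$ is absorbing in $S_{i/N}$.

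\smallskip
\emph{Step 2: Interleaving two chains.}
Let $(E_i)$ and $(E'_i)$ be the chains obtained from $h,h'\in F$. We claim that
\begin{equation} \label{e:close1}
\partial(h_*e_n,h'_*e_n)=\partial(E_N,E'_N)\le1/N.
\end{equation}
Continue both sequences symmetrically, by $E_{2N-i}=E_i$ and $E'_{2N-i}=E'_i$. Then
$$E_N=E_0E_1\cdots E_{2N}.$$
For each $i$, the idempotents $E_i$ and $E'_i$ are absorbing in the same monoid, so $\partial(E_iE'_iE_i,E_i)=0$. By Lemma \ref{l:metric}(2), $E_N$ is at distance zero from
\begin{equation} \label{e:prod}
\prod_{i=0}^{2N}E_iE'_iE_i=\prod_{i=1}^{2N}\bigl(E'_{i-1}E_{i-1}E_iE'_i\bigr).
\end{equation}
Products are taken in increasing order of $i$. The equality uses $E_0=E_{2N}=\one$ and $E'_iE'_i=E'_i$.

Let $1\le i\le N$. Since $E_{i-1}E_i=E_i$ and $E'_i=E'_{i-1}E'_i$, the $i$-th factor on the right of \eqref{e:prod} equals
$$(E'_{i-1}E_iE'_{i-1})\,E'_i.$$
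By Lemma \ref{l:levels}(2), $\partial(E_i,S_{(i-1)/N})\le1/N$. So \eqref{e:abs} shows that this factor is within $1/N$ of $E'_{i-1}E'_i$. For $i>N$ the factor equals $E'_{i-1}(E'_iE_{i-1}E'_i)$, and the same estimate holds. By Lemma \ref{l:metric}(2), the whole product is within $1/N$ of $\prod_{i=1}^{2N}E'_{i-1}E'_i=E'_N$. This proves \eqref{e:close1}.

\smallskip
\emph{Step 3: Conclusion.}
By Lemma \ref{l:levels}(4), $e_n$-almost every $g$ lies in $\Sur_0$. Fix $h'\in F$. Given a finite cover of $\Sur_0$, some member $C$ contains $h'g$ for $e_n$-almost every $g$. By \eqref{e:close1}, for each $h\in F$ we have $d(hg,C)<\eps$ for $e_n$-almost every $g$. Since $F$ is finite, one $g\in\Sur_0$ works for all $h$.
\end{proof}

\begin{remark}
Chains of idempotent ultrafilters are a classical tool, used in Gowers' theorem on $c_0$ \cite{Go} and in the partition theorems of \cite{BBH}. A generalization of the finite Gowers theorem underlies the result on the Lelek fan \cite{BaKw}. In \cite{Go,BBH} the chain is built so that the given homomorphisms send its members to one another. We impose no such equations. They are replaced by Step 2, which shows that \emph{any} two absorbing chains end at nearly the same point.
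\end{remark}

\subsection*{The annulus}

Now let $\Omega=\Psi\setminus P_0$, regard $q$ as a map $\Omega\to(0,1)$, and let $V$ consist of $\R^2$-valued functions. We regard $(\tau q,f)\in\Ecal_\Psi$ as an element of $V$ by restricting it to $\Omega$ and letting $\tau$ take values in $I$. This does not decrease distances. Accordingly, the elements of $\Mcal_\A$ act on $I\times I$.

A \emph{state} is a pair $a=(t,b)\in I\times\Sigma$, identified with the element $z\mapsto(t,b(z))$ of $V$. We call $t$ its \emph{level}.

\begin{defin}
Let $a,a'$ be states whose levels lie in a possibly degenerate interval $J\subseteq I$. A \emph{transition from $a$ to $a'$ over $J$} is an element $v\in V$ such that
\begin{enumerate}
\item $a+v=(\tau q,f)$, where $\tau\colon(0,1)\to J$ is continuous and $f$ maps every fiber in $\Omega$ onto $I$;
\item $v=0$ where $q$ is close enough to $0$, and $a+v=a'$ where $q$ is close enough to $1$.
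\end{enumerate}
Let $S_J(a,a')$ be the closed set of all $p\in\beta V$ such that, for every $s$, $p$-almost every $v$ is such a transition and vanishes where $q\le s$.
\end{defin}

The map $\tau$ need not be monotone. For $a=(t,b)$, the set $S_{\{t\}}(a,a)$ does not depend on $t$, and we denote it by $S(b)$.

Let $\Phi=(\varphi,h)\in\Mcal_\A$. It sends the state $a=(t,b)$ to the state $\Phi a=(\varphi(t),h_tb)$. For a transition $v$ starting at $a$, put
$$\Phi_av=\Phi\circ(a+v)-\Phi a.$$

\begin{lem} \label{l:trans} \
\begin{enumerate}
\item $S_J(a,a')$ is nonempty. If the level of $a$ does not exceed that of $a'$, it contains an ultrafilter concentrated on transitions with nondecreasing $\tau$.
\item If $p\in S_J(a,a')$ and $p'\in S_J(a',a'')$, then
$$pp'\in S_J(a,a''),\qquad \Phi_ap\in S_{\varphi(J)}(\Phi a,\Phi a'),\qquad \Phi_a(pp')=(\Phi_ap)(\Phi_{a'}p').$$
In particular, $S(b)$ is a closed submonoid of $\beta V$.
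\item Let $a=(t,b)$, and let $e$ be a minimal idempotent of $S(b)$. Then $\Phi_ae$ is an absorbing idempotent of $S(h_tb)$.
\item Let $a=(t,b)$, and let $E$ be absorbing in $S(b)$. Then $\partial(EwE,E)\le|J|$ for every $w\in S_J(a,a)$, where $|J|$ is the length of $J$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $a=(t,b)$ and $a'=(t',b')$. By Lemma \ref{l:paths} there is a path $(b_\lambda)$ from $b$ to $b'$ in $\Sigma$. Given $s$, choose a nondecreasing map $\lambda\colon(0,1)\to I$ which equals $0$ up to $s$ and equals $1$ near $1$. The formula
$$(a+v)(z)=\bigl(t+\lambda(qz)(t'-t),\ b_{\lambda(qz)}(z)\bigr)$$
defines a suitable transition which vanishes where $q\le s$. Now use compactness of $\beta V$.

(2) Fix a transition $v$ from $a$ to $a'$. Then $p'$-almost every $v'$ is supported in a set $\{q\ge s'\}$ on which $a+v=a'$. So $a+v+v'$ equals $a'+v'$ on this set and equals $a+v$ outside it. It follows that $v+v'$ is a transition from $a$ to $a''$, and that $\Phi_a(v+v')=\Phi_av+\Phi_{a'}v'$. Also, $\Phi_av$ is a transition from $\Phi a$ to $\Phi a'$ over $\varphi(J)$, and it vanishes wherever $v$ does. The three assertions follow.

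(3) By (2), $S'=\Phi_aS(b)$ is a submonoid of $S(h_tb)$, the element $E=\Phi_ae$ is idempotent, and $ES'E$ is a group. By Theorem \ref{t:abs} and \eqref{e:abs}, it suffices to show that $S'$ is chain connected and $\partial$-dense in $S(h_tb)$.

A transition $v$ from $a$ to $a$ over $\{t\}$ has the form $(0,f-b)$, where $f\in\Sigma$ agrees with $b$ near $P_0$. If $v\ne0$, let $[s_v,s'_v]\subset(0,1)$ be the smallest interval over which $v$ is supported. It is nondegenerate because $q$ is open. Apply Lemma \ref{l:paths} to $b$ and $f$, with a function $\mu$ which equals $1$ on $[s_v,s'_v]$ and vanishes on $[0,s_v^2]$ and near $1$. We obtain transitions $\theta_\lambda v$ from $a$ to $a$ over $\{t\}$ which vanish where $q\le s_v^2$ and satisfy
$$\theta_0v=0,\qquad\theta_1v=v,\qquad\|\theta_\lambda v-\theta_{\lambda'}v\|\le36|\lambda-\lambda'|.$$
Put $\theta_\lambda0=0$. For $w\in S(b)$ we have $\theta_\lambda w\in S(b)$. By Lemma \ref{l:metric}(3) and the uniform continuity of $h_t$, the path $\lambda\mapsto\Phi_a\theta_\lambda w$ is uniformly continuous for $\partial$. It joins $\one$ to $\Phi_aw$ inside $S'$. Thus $S'$ is chain connected.

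Now fix $\delta>0$, and let $v=(0,f-h_tb)$ be a nonzero transition from $\Phi a$ to itself over $\{\varphi(t)\}$. Apply Proposition \ref{p:Psi}(2) to the constant family $h_t$ and the arc $\T\setminus(s_v,s'_v)$. It gives $g\in\Sigma$ which equals $b$ over this arc and satisfies $\|h_tg-f\|<\delta$. Put $\theta v=(0,g-b)$ and $\theta0=0$. For every $w\in S(h_tb)$ we have $\theta w\in S(b)$, and $\partial(\Phi_a\theta w,w)\le\delta$ by Lemma \ref{l:metric}(3). So $S'$ is dense.

(4) Replacing the first coordinate of each transition by zero sends $w$ to an element of $S(b)$. By Lemma \ref{l:metric}(3), this element is within $|J|$ of $w$. Apply \eqref{e:abs}.
\end{proof}

\begin{thm} \label{t:R2}
Let $F\subseteq\Mcal_\A$ be a finite set whose members all coincide on $\{0\}\times I$. Then $F$ is Ramsey for $\Ecal_\Psi$.
\end{thm}
\begin{proof}
Fix an integer $N$ with $2/N<\eps$, and put $J_i=[(i-1)/N,i/N]$.

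\smallskip
\emph{Step 1: An ultrafilter going once around the circle.}
List the points $\varphi^{-1}(i/N)$, for $(\varphi,h)\in F$ and $0\le i\le N$, as $0=t_0<\dots<t_n=1$. Fix $b\in\Sigma$ and a minimal idempotent $e$ of $S(b)$. By Lemma \ref{l:trans}(1), choose
$$\rho_j\in S_{[t_{j-1},t_j]}\bigl((t_{j-1},b),(t_j,b)\bigr)$$
concentrated on transitions with nondecreasing $\tau$. Put
$$a=(0,b),\qquad p=e\rho_1e\rho_2\cdots e\rho_ne.$$
For $p$-almost every $v$ we have $a+v=(\tau q,f)$, where $\tau$ is nondecreasing from $0$ to $1$ and $f=b$ near $P_0$. Hence $a+v\in\Ecal_\Psi$.

Let $\Phi=(\varphi,h)\in F$. Apply Lemma \ref{l:trans}(2) to $p$, and single out the factors $e$ at the levels $\varphi^{-1}(i/N)$. We obtain states $a_i=(i/N,b_i)$ and a factorization
$$\Phi_ap=E_0W_1E_1\cdots W_NE_N,\qquad W_i\in S_{J_i}(a_{i-1},a_i).$$
By Lemma \ref{l:trans}(3), $E_i$ is an absorbing idempotent of $S(b_i)$. The map $h_0=h_1$ is the same for all members of $F$. Therefore $a_0$, $a_N$, $E_0$ and $E_N$ do not depend on $\Phi$.

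\smallskip
\emph{Step 2: Interleaving.}
Let $a'_i,E'_i,W'_i$ be obtained in the same way from $\Phi'\in F$. We claim that
\begin{equation} \label{e:close2}
\partial(\Phi_ap,\Phi'_ap)\le2/N.
\end{equation}
Choose $x_i\in S_{\{i/N\}}(a_i,a'_i)$ and $y_i\in S_{\{i/N\}}(a'_i,a_i)$, with $x_i=y_i=\one$ for $i=0,N$. Since $x_iE'_iy_i\in S(b_i)$, the idempotent $E_i$ is at distance zero from $E_ix_iE'_iy_iE_i$. Substitute these expressions for all $E_i$, and use $E_0=E'_0$ and $E_N=E'_N$. By Lemma \ref{l:metric}(2), $\Phi_ap$ is at distance zero from
$$\prod_{i=1}^NE'_{i-1}U_iE'_i,\qquad\text{where } U_i=y_{i-1}E_{i-1}W_iE_ix_i\in S_{J_i}(a'_{i-1},a'_i).$$
On the other hand, $\Phi'_ap=\prod_{i=1}^NE'_{i-1}W'_iE'_i$. Choose $R_i\in S_{J_i}(a'_i,a'_{i-1})$ and bracket one product in two ways:
$$E'_{i-1}U_i\,\bigl(E'_iR_iE'_{i-1}W'_iE'_i\bigr)=\bigl(E'_{i-1}U_iE'_iR_iE'_{i-1}\bigr)\,W'_iE'_i.$$
By Lemma \ref{l:trans}(4), the left side is within $1/N$ of $E'_{i-1}U_iE'_i$, and the right side is within $1/N$ of $E'_{i-1}W'_iE'_i$. So corresponding factors of the two products are within $2/N$. Lemma \ref{l:metric}(2) gives \eqref{e:close2}.

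\smallskip
\emph{Step 3: Conclusion.}
For $p$-almost every $v$, the map $g=a+v$ lies in $\Ecal_\Psi$, and $\Phi g=a_0+\Phi_av$ for all $\Phi\in F$. Fix $\Phi'\in F$. Given a finite cover of $\Ecal_\Psi$, some member $C$ satisfies $C-a_0\in\Phi'_ap$. By \eqref{e:close2}, for each $\Phi\in F$ we have $d(\Phi g,C)<\eps$ for $p$-almost every $v$. Since $F$ is finite, one $g$ works for all $\Phi$.
\end{proof}

\section{Universal minimal systems}

A \emph{$G$-system} is a nonempty compact Hausdorff space with a jointly continuous action of $G$. The group $G$ is \emph{extremely amenable} if every $G$-system has a fixed point.

\begin{lem} \label{l:KPT}
Let $X,A$ be compact metric spaces, let $K\le G\le H(X)$, and let $\Ecal$ be a set of maps $X\to A$. Assume the following for every $\eps>0$.
\begin{enumerate}
\item $\Ecal$ contains an $\eps$-map.
\item For all $f,f'\in\Ecal$ there is $\gamma\in G$ with $d(f\gamma,f')\le\eps$.
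\item For all $f\in\Ecal$ and $k_0,\dots,k_r\in K$ there are $\pi\in\Ecal$ and a set $\{h_0,\dots,h_r\}$, Ramsey for $\Ecal$, such that $d(fk_i,h_i\pi)\le\eps$ for all $i$.
\end{enumerate}
Then $K$ has a fixed point in every $G$-system.
\end{lem}
\begin{proof}
Suppose that $K$ fixes no point of the $G$-system $Y$. Then there are closed sets $O_1,\dots,O_r$ covering $Y$ and elements $k_j\in K$ with $k_jO_j\cap O_j=\emptyset$. By compactness there is $\delta>0$ such that
\begin{equation} \label{e:disj}
k_juO_j\cap u'O_j=\emptyset\quad\text{for all $j$ and all $u,u'\in G$ within $\delta$ of $\id$.}
\end{equation}
Choose $f\in\Ecal$ and $\eps>0$ such that $d(fz,fz')\le4\eps$ implies $d(z,z')<\delta$. Fix $y\in Y$. By (2), the sets
$$C_j=\{f'\in\Ecal:\ d(f',f\gamma)\le\eps\text{ for some }\gamma\in G\text{ with }\gamma y\in O_j\}$$
cover $\Ecal$.

Put $k_0=\id$, and take $\pi,h_0,\dots,h_r$ from (3). There are $j$ and $g\in\Ecal$ with $d(h_ig,C_j)<\eps$ for all $i$. By (2) and uniform continuity, there is $\gamma\in G$ with $d(h_i\pi\gamma,h_ig)\le\eps$ for all $i$. Hence for each $i$ there is $\gamma_i\in G$ such that
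$$\gamma_iy\in O_j,\qquad d(fk_i\gamma,f\gamma_i)\le4\eps.$$
Then $u_i=k_i\gamma\gamma_i^{-1}$ is within $\delta$ of $\id$. But $k_ju_0\gamma_0y=k_j\gamma y=u_j\gamma_jy$, which contradicts \eqref{e:disj}.
\end{proof}

\begin{f}[Effros \cite{Ef}] \label{f:Effros}
For a continuous transitive action of a Polish group on a Polish space, the orbit maps are open. In particular, a continuous surjective homomorphism of Polish groups is open.
\end{f}

\begin{cor} \label{c:univ}
Let a Polish group $G$ act continuously and transitively on a compact metric space $X$. If the stabilizer $G_x$ has a fixed point in every $G$-system, then $M(G)=X$.
\end{cor}
\begin{proof}
The system $X$ is minimal. Let $Y$ be a minimal $G$-system and let $y\in Y$ be fixed by $G_x$. Then $\gamma x\mapsto\gamma y$ is a well defined equivariant function $X\to Y$. It is continuous by Fact \ref{f:Effros}, and onto by minimality.
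\end{proof}

\begin{thm}[Uspenskij's problem] \label{t:P}
Let $P$ be the pseudo-arc. For every $x\in P$ the group $H(P)_x$ is extremely amenable. The natural action on $P$ is the universal minimal system of $H(P)$.
\end{thm}
\begin{proof}
Apply Lemma \ref{l:KPT} to $K=G=H(P)_x$ and $\Ecal=\Ecal_P$. Conditions (1) and (2) hold by Proposition \ref{p:P}. For (3), note that $fk_i\in\Ecal_P$. By Proposition \ref{p:P}(1), for large $n$ each $fk_i$ is within $\eps$ of $h_i\pi_n$ with $h_i\in\Sur_0$. The set $\{h_0,\dots,h_r\}$ is Ramsey by Theorem \ref{t:R1}. Thus $H(P)_x$ is extremely amenable. Since $P$ is homogeneous, Corollary \ref{c:univ} gives $M(H(P))=P$.
\end{proof}

\begin{thm} \label{t:Psi}
The natural action on the circle of pseudo-arcs $\Psi$ is the universal minimal system of $H_+(\Psi)$.
\end{thm}
\begin{proof}
The group $G=H_+(\Psi)$ is open in $H(\Psi)$, hence Polish. Its orbits are open by Facts \ref{f:BJ} and \ref{f:Effros}. Since $\Psi$ is connected, $G$ is transitive. Let $K\le G$ be the pointwise stabilizer of $P_0$.

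We check the conditions of Lemma \ref{l:KPT} for $K\le G$ and $\Ecal=\Ecal_\Psi$. The first two hold by Propositions \ref{p:Psi}(1) and \ref{p:homPsi}(1). For the third, let $\zeta\in\Ecal_\Psi$ and $k_0,\dots,k_r\in K$. The maps $\zeta k_i$ lie in $\Ecal_\Psi$ and coincide on $P_0$. Given $0<\eta<1/4$, for large $n$ there are $\Phi^i=(\varphi^i,h^i)\in\Mcal_\A$ with $d(\zeta k_i,\Phi^i\pi_n)\le\eta$. Restricting to $P_0$ gives $\|h^i_0-h^0_0\|\le2\eta$. Replace $h^i$ by the normalization of the function
$$(t,u)\mapsto h^i_t(u)+h^0_0(u)-h^i_0(u).$$
By \eqref{e:norm1}, this changes $\Phi^i$ by at most $4\eta$. The new maps coincide on $\{0\}\times I$, so they form a Ramsey set by Theorem \ref{t:R2}.

Now let $Y$ be a $G$-system, and fix $x\in P_0$. By Lemma \ref{l:KPT}, the closed set $Y^K$ of $K$-fixed points is nonempty. Restriction to $P_0$ is a continuous homomorphism $G_x\to H(P_0)_x$ with kernel $K$. It is onto by Proposition \ref{p:homPsi}(2), and open by Fact \ref{f:Effros}. So $G_x$ preserves $Y^K$, and its action there factors through a jointly continuous action of $H(P_0)_x$. By Theorem \ref{t:P}, this action has a fixed point. Corollary \ref{c:univ} completes the proof.
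\end{proof}

\begin{f}[Hoehn--Oversteegen \cite{HO}] \label{f:HO}
Every nondegenerate homogeneous continuum in the plane is homeomorphic to $\T$, $P$ or $\Psi$.
\end{f}

\begin{cor} \label{c:plane}
For every homogeneous plane continuum $X$ there is an open subgroup $G\le H(X)$ of index at most two such that $M(G)=X$, with the natural action.
\end{cor}
\begin{proof}
The case of a point is trivial. Otherwise combine Fact \ref{f:HO} with Pestov's theorem \cite{Pe98} and Theorems \ref{t:P} and \ref{t:Psi}.
\end{proof}

\section{Minimal systems and tameness} \label{s:tame}

\begin{thm} \label{t:list}
Up to isomorphism, $H(P)$ has exactly two minimal systems, the point and $P$. The group $H_+(\Psi)$ has exactly three: the point, $\T$ and $\Psi$.
\end{thm}
\begin{proof}
By Theorems \ref{t:P} and \ref{t:Psi}, we have to determine the closed invariant equivalence relations $R$ on $P$ and on $\Psi$.

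Let $R$ relate distinct points $x,y$ of $P$, and take $x$ as the base point. Given $z\in P$ and $n$, Tietze's theorem gives $f'\in\Ecal_P$ with $f'(y)=\pi_n(z)$. By Proposition \ref{p:P}(2), there are $\gamma\in H(P)_x$ with $\pi_n(\gamma y)$ arbitrarily close to $\pi_n(z)$. Taking $n$ large, we see that the $H(P)_x$-orbit of $y$ is dense. Hence $R=P\times P$.

Now consider $\Psi$. If $R$ relates distinct points of one fiber, then it identifies each fiber to a point. This follows from the previous paragraph, Proposition \ref{p:homPsi}(2) and transitivity.

Suppose that $R$ relates points $x,y$ in different fibers. We may assume that $x\in P_0$. Let $z\notin P_0$ and $n\in\N$. By Proposition \ref{p:Psi}(3), there is $f\in\Sigma$ with $f(y)=\xi_n(z)$. Join $\xi_n$ to $f$ by a path $(f_\lambda)$ in $\Sigma$. Choose a map $\mu\colon\T\to I$ with $\mu(0)=0$ and $\mu(qy)=1$, and put $f'(w)=f_{\mu(qw)}(w)$. Choose an increasing homeomorphism $\tau$ of $I$ with $\tau(qy)=qz$. Then $(\tau q,f')\in\Ecal_\Psi$ sends $x$ to $\pi_n(x)$ and $y$ to $\pi_n(z)$. By Proposition \ref{p:homPsi}(1), with $n$ large, the orbit of $(x,y)$ comes arbitrarily close to $(x,z)$. Since $\Psi\setminus P_0$ is dense, $R=\Psi\times\Psi$.
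\end{proof}

A sequence $(f_j)$ of real functions on a set is \emph{independent} if there are $\alpha<\beta$ such that, for any disjoint finite sets $L,L'\subset\N$, some point $z$ satisfies $f_j(z)<\alpha$ for $j\in L$ and $f_j(z)>\beta$ for $j\in L'$. A $G$-system $X$ is \emph{tame} if for no $f\in C(X)$ the orbit $fG$ contains an independent sequence.

\begin{f}[\cite{GM-c}; see also \cite{Me}] \label{f:tame}
Every circularly ordered $G$-system is tame.
\end{f}

\begin{cor}
The systems $(H(P),P)$ and $(H_+(\Psi),\Psi)$ are not tame. Every tame $H(P)$-system, and in particular every circularly ordered one, has a fixed point. The circle is the only nontrivial tame minimal system of $H_+(\Psi)$.
\end{cor}
\begin{proof}
Choose a copy of $\{0,1\}^\N$ in $P\setminus\{x\}$, and extend its coordinate functions to maps $f_j\in\Ecal_P$. By Proposition \ref{p:P}(2), there are $\gamma_j\in H(P)$ with $\|\pi_0\gamma_j-f_j\|\le1/4$. The sequence $(\pi_0\gamma_j)$ is independent, so $P$ is not tame. Identifying $P$ with $P_0$, we can extend this function and these homeomorphisms to $\Psi$, by Tietze's theorem and Proposition \ref{p:homPsi}(2). So $\Psi$ is not tame either.

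Every system contains a minimal subsystem, and tameness passes to subsystems. The remaining assertions now follow from Theorem \ref{t:list} and Fact \ref{f:tame}.
\end{proof}

\begin{remark}
Pestov's example has two features: the universal minimal system is the underlying continuum, and it is tame. The first holds for every homogeneous plane continuum. Among the nondegenerate ones, the second holds only for the circle.
\end{remark}

\end{document}
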